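# A dimension-free invertibility principle for Haar matrices, and Brown measure convergence for invariant ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a noncommutative polynomial with arbitrary bounded matrix coefficients. We prove that at independent Haar matrices from $U(n)$ or $SO(n)$ it is polynomially as well invertible as at any deterministic point of the group. The constants depend neither on the dimension nor on the coefficients. As a consequence, the eigenvalue distribution of every $*$-polynomial in independent unitarily or orthogonally invariant normal matrices converges almost surely to the Brown measure predicted by free probability. The same holds for $A+UBU^*$ and $AUBU^*$, with $U$ Haar unitary, for arbitrary non-normal $A,B$ with non-scalar limits.

## 1. Introduction

For a $q\times q$ matrix $Y$, let $\mu_Y$ be its empirical eigenvalue measure and $s_1(Y)\ge\dots\ge s_q(Y)=s_{\min}(Y)$ its singular values. Put
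$$\nu_Y(t)=\tfrac1q\,\#\{j:s_j(Y)\le t\}.$$
We write $\operatorname{tr}=q^{-1}\operatorname{Tr}$. Limit operators belong to a von Neumann algebra with a faithful normal tracial state $\tau$. The *Brown measure* $\mu_y$ of such an operator is the probability measure with logarithmic potential $\tau(\log|y-z|)$ [4].

Free probability computes the limiting $*$-moments of polynomials in independently rotated matrices, and predicts that their eigenvalues follow the Brown measure of the limit. Moments alone do not imply this. The nilpotent Jordan block converges in $*$-moments to a Haar unitary, yet all its eigenvalues are zero. One must also control small singular values.

### Previous results

Rudelson and Vershynin [20] proved $\mathbb P\{s_{\min}(D+U)\le t\}\le t^cn^C$ for Haar unitary $U$ and arbitrary $D$, together with an orthogonal analogue. This removed the main hypothesis from the single ring theorem of Guionnet, Krishnapur and Zeitouni [11].

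Convergence is also known for sums of Haar matrices (Basak and Dembo [2]) and for random walks with bi-invariant steps (Driver et al. [10]). Ho and Zhong [15] treated $A+U\Sigma V$ when $A$ is Hermitian or unitary, and for other $A$ under regularity hypotheses. Zhou [23] treated $A+iUBU^*$ for Hermitian $A,B$ with at most two eigenvalues each.

General polynomials have been treated for matrices with independent entries. Cook, Guionnet and Husson [8] handled quadratic polynomials in Ginibre matrices, and Han [12] arbitrary degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong [6] handled all GUE polynomials. Han [13] extended this to Wigner and i.i.d. matrices with bounded densities.

To my knowledge, convergence was open for general polynomials in Haar matrices, and even for $A+iUBU^*$ with general Hermitian $A,B$.

### New results

Throughout, $G_n$ is $U(n)$ or $SO(n)$, and $\mathbf U=(U_1,\dots,U_m)$ consists of independent Haar elements of $G_n$. Write $\hat U=I_k\otimes U$. A *polynomial of complexity at most $d$* is a map $P:G_n^m\to M_{kn}(\mathbb C)$, with $k,m\le d$, that is a sum of at most $d$ terms
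$$C_0\hat U_{i_1}^{\pm1}C_1\cdots\hat U_{i_r}^{\pm1}C_r,\qquad 0\le r\le d .$$
The $C_j\in M_{kn}(\mathbb C)$ are arbitrary deterministic matrices of norm at most one. Put $\sigma(P)=\max_{\mathbf V\in G_n^m}s_{\min}(P(\mathbf V))$.

**Theorem 1.1 (invertibility principle).** For every $d$ there are $C,c>0$ with the following property. For every $n$, every $P$ of complexity at most $d$, every $\mathbf V\in G_n^m$ and every $0<t<1$,
$$\mathbb E\,\nu_{P(\mathbf U)}(t)\le \nu_{P(\mathbf V)}(t^c)+Ct^c. \tag{1.1}$$
In particular, $\mathbb P\{s_{\min}(P(\mathbf U))\le t\}\le Cn\,t^c/\sigma(P)$.

For example, take $P(U)=(I+D)^{-1}(D+U)$ with $D\ge0$ diagonal. Then $P(I)=I$, and we recover the unitary theorem of [20]. If $\operatorname{dist}(D,O(n))\ge\delta$ with $\delta\le 1$, some diagonal reflection $V$ gives $s_{\min}(P(V))\ge\delta/3$. Treating both components of $O(n)$ gives the bound $Cnt^c/\delta$. This removes the bound on $\|D\|$ from [20, Theorem 1.2], a possibility raised there.

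In the remaining statements, $p$ is a fixed noncommutative $*$-polynomial, or a square matrix of such polynomials. All sequences of deterministic matrices are bounded in norm. Convergence of measures is weak convergence.

**Theorem 1.2 (all polynomials in invariant ensembles).** Let $A_{n,1},\dots,A_{n,m}$ be normal matrices with $\mu_{A_{n,j}}\to\mu_j$. Let the $U_j$ be independent Haar unitaries. If the $A_{n,j}$ are real, the $U_j$ may instead be Haar on $O(n)$. Then for every $p$, almost surely,
$$\mu_{p(U_1A_{n,1}U_1^*,\dots,U_mA_{n,m}U_m^*)}\longrightarrow\mu_{p(a_1,\dots,a_m)},$$
where the $a_j$ are $*$-free normal operators with distributions $\mu_j$.

No regularity of the $\mu_j$ and no rate of convergence is assumed. By conditioning, the $A_{n,j}$ may be random and independent of $\mathbf U$, provided the hypotheses hold almost surely.

For sums and products, normality is unnecessary. The next theorem is the non-Hermitian counterpart of Voiculescu's theorem on free convolution [22].

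**Theorem 1.3 (sums and products).** Let $A_n,B_n$ be arbitrary matrices converging in $*$-moments to $a,b$, neither of which is a scalar. Take $a,b$ to be $*$-free, and let $U$ be Haar on $U(n)$. Then almost surely
$$\mu_{A_n+UB_nU^*}\to\mu_{a+b},\qquad \mu_{A_nUB_nU^*}\to\mu_{ab}.$$

The non-scalar hypothesis cannot be dropped: take a Jordan block and $B_n=I$.

For arbitrary polynomials in arbitrary matrices, convergence holds for Haar matrices as soon as it holds for one deterministic choice.

**Theorem 1.4 (exact criterion).** Let a tuple $\mathbf A_n$ converge jointly in $*$-moments to $\mathbf a$. Let $\mathbf u$ consist of Haar unitaries $*$-free from each other and from $\mathbf a$. The following are equivalent.

1. Almost surely, $\mu_{p(\mathbf A_n,\mathbf U)}\to\mu_{p(\mathbf a,\mathbf u)}$.
2. For some deterministic $\mathbf V_n\in G_n^m$, the matrices $p(\mathbf A_n,\mathbf V_n)$ converge in $*$-moments to some operator $y_0$, and their eigenvalue measures converge to $\mu_{y_0}$.

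Both hold if the matrices in $\mathbf A_n$ are block diagonal, with common blocks of bounded size.

The last sentence covers all polynomials in Haar matrices and in bi-invariant matrices $UDV$. We also obtain an approximation theorem for Fuglede–Kadison determinants over the free group $F_m$.

**Theorem 1.5 (determinants).** Let $p\in M_k(\mathbb C[F_m])$ act injectively on $\ell^2(F_m)^k$. For independent Haar unitaries, $\frac1{kn}\log|\det p(\mathbf U)|\to(\operatorname{tr}\otimes\tau)\log|p(\mathbf u)|$ almost surely.

For $k=1$, every nonzero $p$ is injective [18].

### Method

We reduce Theorem 1.1 to the pencil $I+T(\hat U-I)$, with $T$ arbitrary. The main step, in Section 5, differentiates an approximate kernel vector along the group. If that vector lies in $W\otimes\mathbb C^n$ for a proper subspace $W\subset\mathbb C^k$, then $T$ preserves $W\otimes\mathbb C^n$ up to bounded rank. A compression removes the bounded-rank error, and we induct on $k$. This step is by contradiction and gives no explicit exponent $c$.

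Several ingredients have precedents. Low-rank rotations and Remez inequalities are used in [20], and rank martingales in [3]. Linearization is standard [14]. Irreducible pencils, logarithmic derivatives and the adjoining of a transposed pencil appear in [12, 13] for independent entries and fixed coefficients. Section 4 is a finite-dimensional relative of the integration by parts in [1, 5].

## 2. Plane rotations

Let $\mathfrak g$ be the Lie algebra of $G_n$. Its complexification $\mathfrak g_{\mathbb C}$ is $M_n(\mathbb C)$ or the space of complex skew-symmetric matrices. A *plane rotation* is a matrix
$$e^{\theta J}=I+(\sin\theta) J+(1-\cos\theta)J^2,$$
where $J\in\mathfrak g$ has rank at most two and $-J^2$ is a projection. The standard orthogonal basis of $\mathfrak g$ consists of such $J$.

**Lemma 2.1.** Let $f(\theta)$ be a nonzero rational function of $e^{i\theta}$ of degree at most $D$, on $[0,2\pi]$.

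- (a) The set where $|f'|>\lambda|f|$ has measure at most $CD^2/\lambda$.
- (b) The function $\log|f|$ is within $CD$ of a constant in $L^4$.

If instead $f$ is a trigonometric polynomial of degree at most $D$ with $f(0)=1$, then:

- (c) The set where $|f|\le s$ has measure at most $CDs^{1/(2D)}$.

*Proof.* Let $\zeta_j$ be the zeros and poles. Part (a) follows from $|f'/f|\le\sum_j|e^{i\theta}-\zeta_j|^{-1}$. Part (b) holds because $\log|e^{i\theta}-\zeta|-\log^+|\zeta|$ is bounded in $L^4$ uniformly in $\zeta$.

For (c), write $|f|=\prod_j|e^{i\theta}-\zeta_j|/|1-\zeta_j|$, with at most $2D$ factors. We may assume $r=s^{1/(2D)}\le1/2$. If $|f|\le s$, some factor is at most $r$. This forces $|1-\zeta_j|\le4$ and $|e^{i\theta}-\zeta_j|\le4r$. ∎

**Lemma 2.2.** Suppose $G_n\ne SO(1)$, and let $U'$ be Haar on the stabilizer of $e_1$. There is a random plane rotation $R=e^{\theta J}$ such that $RU'$ and $U'R^{-1}$ are Haar on $G_n$. Here $\theta,J,U'$ are independent, and $\theta$ has density at most $C\sqrt n$.

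*Proof.* A uniform unit vector can be written as $(\cos\theta)e_1+(\sin\theta)y$. Here $y$ is a unit vector with $\operatorname{Re}\langle y,e_1\rangle=0$, and $\theta$ is independent of $y$ with the stated density bound.

Write $y=i\alpha e_1+be'$, with $b\ge0$ and $e'\perp e_1$ a unit vector. In the real case $\alpha=0$. Take $J=\left(\begin{smallmatrix}i\alpha&-b\\ b&-i\alpha\end{smallmatrix}\right)$ on $\operatorname{span}(e_1,e')$, or $J=i\alpha e_1e_1^*$ if $b=0$. Then $Re_1$ is uniform, so $RU'$ is Haar. Inversion gives the other claim. ∎

**Lemma 2.3.** Let $F\in L^4(G_n^m)$. Suppose that replacing any one $U_i$ by $U_iR$, for any fixed plane rotation $R$, changes $F(\mathbf U)$ by at most $b$ in $L^4$. Then $\|F-\mathbb EF\|_4\le Cb\sqrt{mn}$.

In particular, if $P$ has complexity at most $d$ and $\det P\not\equiv0$, then
$$\big\|\operatorname{tr}\log|P(\mathbf U)|-\mathbb E\operatorname{tr}\log|P(\mathbf U)|\big\|_4\le C_d\,n^{-1/2}.\tag{2.1}$$

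*Proof.* Reveal the columns one at a time. When column $j$ of $U_i$ is revealed, take an independent $R$ from Lemma 2.2 for the subgroup fixing $e_1,\dots,e_{j-1}$. (The last column in $SO(n)$ reveals nothing.) The conditional law of $U_iR^{-1}$ after this step equals the conditional law of $U_i$ before it. The martingale difference is therefore a conditional expectation of $F(\mathbf U)-F(\dots,U_iR^{-1},\dots)$, and has $L^4$ norm at most $b$. Apply Burkholder's inequality.

For (2.1), note that $\log|\det P|\in L^4$, since $\det P$ is a nonzero real-analytic function on a compact connected manifold. Along a circle $\theta\mapsto U_ie^{\theta J}$, the change in $P$ has range in a fixed subspace of dimension at most $C_d$. So $\det P$ is a trigonometric polynomial of degree at most $C_d$ on this circle. Haar invariance and Lemma 2.1(b) give the hypothesis with $b=C_d/n$. ∎

## 3. Reduction to pencils

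For $T\in M_k(\mathbb C)\otimes M_n(\mathbb C)$, define
$$M_T(U)=I+T(\hat U-I),\qquad K=\max(1,\|T\|).$$
Let $U$ be Haar on $G_n$. The next two propositions are proved in Sections 4 and 5. They hold for all $t>0$, with constants depending only on $k$.

**Proposition 3.1.** $\mathbb E\,\nu_{M_T(U)}(t)\le CK^C(t+n^{-1/2})^c$.

**Proposition 3.2.** There is $L\ge1$ such that $\mathbb P\{s_{\min}(M_T(U))\le t\}\le 2Kn\,t^{1/L}$.

Use Proposition 3.2 when $n\le t^{-1/(2L)}$, and Proposition 3.1 otherwise. This gives
$$\mathbb E\,\nu_{M_T(U)}(t)\le CK^Ct^c.\tag{3.1}$$

*Proof of Theorem 1.1.* Fixing some of the variables does not increase complexity. We can therefore replace $U_i$ by $V_i$ one variable at a time, at the cost of replacing $c$ by $c^m$. So assume $m=1$. Absorbing $V$ into the coefficients, assume also $V=I$.

We claim that
$$P(U)=D+\alpha X(I+\Gamma X)^{-1}\beta,\qquad X=I_\ell\otimes(U-I),\quad D=P(I),\tag{3.2}$$
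where $\ell,\|\alpha\|,\|\beta\|,\|\Gamma\|\le C_d$ and $I+\Gamma X$ is always invertible. Constants have this form, as do $\hat U=I+X$ and $\hat U^{-1}=I-X(I+X)^{-1}$. Sums are obtained by direct sums. The product of two such expressions is given by
$$D=D_1D_2,\quad \alpha=(\alpha_1,\ D_1\alpha_2),\quad \beta=\begin{pmatrix}\beta_1D_2\\ \beta_2\end{pmatrix},\quad \Gamma=\begin{pmatrix}\Gamma_1&-\beta_1\alpha_2\\0&\Gamma_2\end{pmatrix}.$$
This proves (3.2).

Let $2t\le\delta\le1$. Obtain $D'$ from $D$ by raising all singular values below $\delta$ to $\delta$, and put $Q=P+D'-D$. By interlacing,
$$\nu_{P(U)}(t)\le\nu_D(\delta)+\nu_{Q(U)}(t).$$
Set $T=\Gamma+\beta D'^{-1}\alpha$, so that $\|T\|\le C/\delta$. By (3.1), $M_T(U)=I+TX$ is almost surely invertible. The Woodbury identity gives
$$Q(U)^{-1}=D'^{-1}-D'^{-1}\alpha X\,M_T(U)^{-1}\beta D'^{-1}.$$
Hence $s_j(Q^{-1})\le\delta^{-1}+C\delta^{-2}s_j(M_T^{-1})$, and so $\nu_Q(t)\le C\nu_{M_T}(Ct/\delta^2)$. By (3.1),
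$$\mathbb E\,\nu_{P(U)}(t)\le\nu_D(\delta)+C\delta^{-C}t^c.$$
Taking $\delta$ to be a small power of $t$ proves (1.1) for small $t$. Enlarging $C$ covers the other values.

For the last assertion of the theorem, choose $\mathbf V$ attaining $\sigma(P)\le d$. If $t^c<\sigma(P)$, apply Markov's inequality to (1.1). Otherwise the bound is trivial. ∎

## 4. Proof of Proposition 3.1

We induct on $k$. We may assume $\varepsilon:=t+n^{-1/2}<1/16$. Write $M=M_T(U)$ and
$$B=T\hat U,\qquad S=t^2(M^*M+t^2)^{-1},\qquad S'=t^2(MM^*+t^2)^{-1}.\tag{4.1}$$
Put $Z=B^*S'B\ge0$. Let $\rho=\mathrm{id}\otimes\operatorname{tr}$ be the normalized partial trace onto $M_k(\mathbb C)$.

**Integration by parts.** Take $X\in\mathfrak g$ with $\|X\|_{\rm HS}=1$. Let $\mathcal H(\theta)$ be the Hermitian matrix $\left(\begin{smallmatrix}0&M\\ M^*&0\end{smallmatrix}\right)$ evaluated at $Ue^{\theta X}$. At $\theta=0$ we have $\dot M=B\hat X$ and $\ddot M=B\hat X^2$.

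Choose $\phi$ with $\phi'(x)=t\arctan(x/t)$. Since $\phi''(x)=t^2/(x^2+t^2)$,
$$\frac{\phi'(x)-\phi'(y)}{x-y}\ge\min(\phi''(x),\phi''(y))\ge\phi''(x)\phi''(y).$$
In an eigenbasis of $\mathcal H$ with eigenvalues $\lambda_a$, it follows that
$$\frac{d^2}{d\theta^2}\operatorname{Tr}\phi(\mathcal H)=\sum_{a,b}\frac{\phi'(\lambda_a)-\phi'(\lambda_b)}{\lambda_a-\lambda_b}|\dot{\mathcal H}_{ab}|^2+\operatorname{Tr}\big(\phi'(\mathcal H)\ddot{\mathcal H}\big)\ge2\operatorname{Tr}(Z\hat XS\hat X^*)-\pi kKt.$$
The left side has mean zero by Haar invariance. Thus $\mathbb E\operatorname{Tr}(Z\hat XS\hat X^*)\le CKt$.

Now sum over an orthonormal basis of $\mathfrak g$. The sum $\sum_XXYX^*$ equals $(\operatorname{Tr}Y)I$ for $U(n)$, and $\frac12((\operatorname{Tr}Y)I-Y^{\mathsf T})$ for $SO(n)$. Partial transposition preserves the Hilbert–Schmidt norm, so the transpose term contributes at most $\|Z\|_{\rm HS}\|S\|_{\rm HS}\le K^2kn$. Dividing by $n^2$ gives
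$$\mathbb E\operatorname{Tr}\big(\rho(Z)\rho(S)\big)\le CK^2(t+1/n).$$

A plane rotation changes $S$ by a matrix of rank at most $4k$ and norm at most one. By Lemma 2.3, $\mathbb E\|\rho(S)-\mathbb E\rho(S)\|\le Cn^{-1/2}$. Therefore
$$\operatorname{Tr}\big(\mathbb E\rho(Z)\,\mathbb E\rho(S)\big)\le CK^2\varepsilon.$$

Let $a=\mathbb E\nu_M(t)$, and let $\gamma$ be the least eigenvalue of $\mathbb E\rho(S)$. Every vector $w$ satisfies
$$\|w\|\le\|M^*w\|+2\|B^*w\|.\tag{4.2}$$
Applying this to the left singular vectors with singular value at most $t$ gives $\operatorname{Tr}\mathbb E\rho(Z)\ge a/32$. Hence
$$a\gamma\le CK^2\varepsilon.\tag{4.3}$$

**Removing one block.** Let $e\in\mathbb C^k$ be a unit eigenvector for $\gamma$. It is deterministic. Put $\Pi=ee^*\otimes I$ and $s=\varepsilon^{1/4}<1/2$. The compression $M'$ of $M$ to $e^\perp\otimes\mathbb C^n$ is a pencil of the same form, with $k-1$ in place of $k$.

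Let $E$ be the spectral projection of $|M|$ for $[0,t]$. Since $E\le2S$, we have $\mathbb E\operatorname{Tr}(E\Pi)\le2n\gamma$. The range of $E$ has a subspace of codimension at most $s^{-2}\operatorname{Tr}(E\Pi)$ on which $\|\Pi v\|\le s\|v\|$. For $v$ in this subspace, $v'=(I-\Pi)v$ satisfies
$$\|v'\|\ge\|v\|/2,\qquad \|M'v'\|\le(t+3Ks)\|v\|\le8Ks\|v'\|.$$
By the min–max principle and the induction hypothesis,
$$a\le2\gamma s^{-2}+\mathbb E\nu_{M'}(8Ks)\le2\gamma s^{-2}+CK^Cs^c.$$
When $k=1$, the subspace is zero and the term involving $M'$ is absent. Multiply by $a\le1$ and use (4.3). This gives $a^2\le CK^2\varepsilon^{1/2}+CK^C\varepsilon^{c/4}$, as required. ∎

## 5. Proof of Proposition 3.2

### 5.1 Bad sequences

In this section everything except $k$ depends on a suppressed index $i\to\infty$, including a scale $N\ge2$. A number, vector or matrix $x$ is

- *moderate* if $\|x\|\le N^C$ for some $C$ and all large $i$;
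- *appreciable* if $\|x\|\ge N^{-C}$ for some $C$ and all large $i$;
- *negligible* if, for every $C$, $\|x\|\le N^{-C}$ for all large $i$.

Every sequence has a subsequence that is negligible or appreciable. We pass to subsequences finitely many times without comment. In particular, bounded integers are taken to be constant. Each singular value of a matrix with boundedly many rows is taken to be negligible or appreciable.

Write $x\approx y$ if $x-y$ is negligible. For matrices, write $x\sim y$ if $x-y$ is a negligible matrix plus a matrix of rank bounded independently of $i$. Both relations are preserved under multiplication by moderate matrices.

A matrix $g\in M_k(\mathbb C)$ acts as $g\otimes I_n$. For $W\subset\mathbb C^k$, let $\Pi_W$ be the orthogonal projection onto $W\otimes\mathbb C^n$, and let $\Pi_W^\perp=I-\Pi_W$.

Call $T$ *bad* if $n$ and $T$ are moderate and $\mathbb P\{s_{\min}(M_T(U))\le t\}$ is appreciable for some negligible $t>0$. Badness is preserved by negligible perturbations of $T$. It is also preserved by $T\mapsto gTg^{-1}$ when $g,g^{-1}\in M_k(\mathbb C)$ are moderate.

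It suffices to show that no bad sequence exists. In that case there is $L$ such that
$$\mathbb P\{s_{\min}(M_T(U))\le N^{-L}\}\le1/N\qquad\text{whenever } N\ge\max(2,n,\|T\|),$$
since counterexamples for $L=1,2,\dots$ would form a bad sequence. Now take $N=t^{-1/L}$. If $N\ge2Kn$, this proves Proposition 3.2. Otherwise its bound exceeds one.

Suppose, then, that bad sequences exist, and **fix the least $k$ for which they do**.

**Lemma 5.1 (compression).** Let $T$ be bad and let $T_1\sim T$ be moderate. There is a subspace $H\subset\mathbb C^n$ of bounded codimension, closed under complex conjugation, such that the compression of $T_1$ to $\mathbb C^k\otimes H$ is bad. Here $H$ is given a real orthonormal basis.

*Proof.* Choose $H$ so that $\mathbb C^k\otimes H$ is orthogonal to the range of the bounded-rank part of $T-T_1$. The compressions of $T$ and $T_1$ then differ negligibly. By a real orthogonal change of basis and iteration, it suffices to show that the compression $T'$ of $T$ to $\mathbb C^k\otimes e_1^\perp$ is bad.

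Write $U=RU'$ as in Lemma 2.2, with $U'=1\oplus U''$. Then
$$M_T(U')=\begin{pmatrix}I&*\\0&M_{T'}(U'')\end{pmatrix}.$$
Suppose $s_{\min}(M_{T'}(U''))>s$, where $0<s<1$. Then $\|M_T(U')^{-1}\|\le4K/s$, and
$$M_T(U)=M_T(U')(I+F),\qquad F=M_T(U')^{-1}T(\hat R-I)\hat U'.$$
The matrix $F$ has rank at most $2k$ and norm at most $8K^2/s$. So $I+F$ has at most $2k$ singular values greater than one, and
$$s_{\min}(I+F)\ge|\det(I+F)|\,(9K^2/s)^{-2k}.$$
Given $U'$ and $J$, this determinant is a trigonometric polynomial in $\theta$ of degree at most $2k$. It equals one at $\theta=0$. Lemma 2.1(c) yields
$$\mathbb P\{s_{\min}(M_T)\le(s/3K)^{4k+2}\}\le\mathbb P\{s_{\min}(M_{T'})\le s\}+C\sqrt n\,s^{1/(4k)}.$$
Choosing the negligible number $s=3Kt^{1/(4k+2)}$ shows that $T'$ is bad.

The case $n=1$ cannot occur. For $U(1)$ the same bound holds without the first term on the right, and for $SO(1)$ we have $M_T=I$. ∎

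**Lemma 5.2 (irreducibility).** Let $T$ be bad.

- (a) If $\Pi_W^\perp T\Pi_W\sim0$, then $W=0$ or $W=\mathbb C^k$.
- (b) If $\beta\in M_k(\mathbb C)$ and $T'$ are moderate and $\beta T\sim T'\beta$, then $\beta$ is negligible or has a moderate inverse.

*Proof.* (a) Suppose $W$ is nonzero and proper. Apply Lemma 5.1 to $T_1=T-\Pi_W^\perp T\Pi_W$. The resulting bad pencil is block triangular. Its diagonal blocks are pencils with $\dim W$ and $k-\dim W$ in place of $k$. If both have least singular value greater than $s\in(0,1)$, the whole pencil has least singular value at least $s^2/(CK)$. So one diagonal block is bad, contradicting the minimality of $k$.

(b) Let $W$ be spanned by the right singular vectors of $\beta$ with negligible singular values. Then $\beta T\Pi_W\sim T'\beta\Pi_W\approx0$. Also $\Pi_W^\perp=\beta^\sharp\beta$ for some moderate $\beta^\sharp$. Hence $\Pi_W^\perp T\Pi_W\sim0$, and (a) applies. ∎

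### 5.2 Differentiating an approximate kernel vector

In this subsection $k$ is arbitrary, and we assume only that $n$ and $T$ are moderate. For $v=\sum_ae_a\otimes v_a\in\mathbb C^k\otimes\mathbb C^n$, let $[v]$ be the $k\times n$ matrix with rows $v_a^{\mathsf T}$. For $X\in\mathfrak g$, put $\partial_XF(U)=\frac d{d\theta}F(Ue^{\theta X})|_{\theta=0}$. Extend this complex-linearly to $X\in\mathfrak g_{\mathbb C}$.

A *kernel field* for $T$ is a smooth map $v:G_n\to\mathbb C^k\otimes\mathbb C^n$ with these properties:

- $\sup\|v\|$ is moderate and $\sup\|M_Tv\|$ is negligible;
- on every circle of plane rotations $\theta\mapsto Ue^{\theta J}$, the coordinates of $v$ are rational functions of $e^{i\theta}$ of uniformly moderate degree.

A point $U$ is *typical* for $v$ if there is a moderate $\lambda$ such that
$$|\partial_XF(U)|\le\lambda\|X\|\,|F(U)|\qquad\text{for all }X\in\mathfrak g_{\mathbb C},$$
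whenever $F$ is a coordinate of $M_Tv$ or a minor of $[v]$.

**Lemma 5.3.** Given a moderate number of kernel fields with uniform bounds, every event of appreciable probability contains a point typical for all of them.

*Proof.* There are moderately many functions $F$ to consider, all of degree at most some moderate $D$. By Lemma 2.1(a) and Haar invariance, $\mathbb P\{|\partial_JF|>\lambda|F|\}\le CD^2/\lambda$ for each standard basis element $J$ of $\mathfrak g$. Take a union bound over $F$ and $J$, with $\lambda$ moderate and sufficiently large. Then expand $X$ in the basis. ∎

At a typical point, uniformly over $\|X\|\le1$, the vector $\partial_Xv$ is moderate and
$$T\hat U\hat Xv+M_T\,\partial_Xv=\partial_X(M_Tv)\approx0.\tag{5.1}$$

**Lemma 5.4 (main lemma).** Let $U$ be typical for a kernel field $v$. Suppose that
$$v(U)\approx v_0=\sum_{a=1}^j\sigma_a\,f_a\otimes h_a,$$
where $(f_a)$ and $(h_a)$ are orthonormal families and all $\sigma_a$ are appreciable. Let $W=\operatorname{span}(f_a)$. Then $\Pi_W^\perp T\Pi_W\sim0$.

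*Proof.* Write $\Pi=\Pi_W$ and $H=\operatorname{span}(h_a)$. The minors of $[v(U)]$ of order $j+1$ are negligible. By typicality, so are their derivatives. The same is true in fixed orthonormal bases extending $(f_a)$ and $(h_a)$.

In these bases, take $a,b>j$ and consider the minor with rows $1,\dots,j,a$ and columns $1,\dots,j,b$. Its derivative differs negligibly from $\sigma_1\cdots\sigma_j\,[\partial_Xv]_{ab}$. Therefore
$$\text{the component of }\partial_Xv\text{ in }W^\perp\otimes H^\perp\text{ is negligible,}\tag{5.2}$$
uniformly over $\|X\|\le1$.

For $x=\sum_{a\le j} f_a\otimes x_a\in W\otimes\bar H^\perp$, set
$$X(x)=\sum_{a\le j}\sigma_a^{-1}\big(x_ah_a^*-\bar h_ax_a^{\mathsf T}\big).$$
This matrix is skew-symmetric, so it belongs to $\mathfrak g_{\mathbb C}$ for either group. The map $x\mapsto X(x)$ is linear and moderate. Since $x_a^{\mathsf T}h_b=0$, we have $\hat X(x)v_0=x$.

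Define a moderate operator $\Lambda=\Pi\Lambda\Pi$ by $\Lambda x=\Pi\,\partial_{X(x)}v$ on $W\otimes\bar H^\perp$, and by zero on the orthogonal complement. The spaces $W\otimes\bar H$ and $W^\perp\otimes H$ have bounded dimension. So (5.1) and (5.2) give $T\hat U\Pi+M_T\Lambda\sim0$. Equivalently,
$$TY\sim-\Lambda,\qquad\text{where } Y=\hat U\Pi+(\hat U-I)\Lambda=\Pi Y\Pi.$$
It follows that
$$\big(I+(\hat U-I)T\big)Y\sim Y-(\hat U-I)\Lambda=\hat U\Pi.$$
Thus $\|Yx\|\ge\|x\|/(6K)$ on a subspace of $W\otimes\mathbb C^n$ of bounded codimension. Since $Y$ maps $W\otimes\mathbb C^n$ to itself, its singular value decomposition provides a moderate $Y'$ with $YY'\sim\Pi$. Finally,
$$\Pi^\perp T\Pi\sim\Pi^\perp TYY'\sim-\Pi^\perp\Lambda Y'=0.\qquad∎$$

### 5.3 The unitary group

Return to a bad $T$ with minimal $k$, and use the notation (4.1). Until the last paragraph of this subsection, $G_n$ may be either group.

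We have $\|S\|,\|S'\|\le1$ and $\|MS\|,\|S'M\|\le t$. By Cramer's rule, every column of $S$ is a kernel field. Use Lemma 5.3 to choose $U$ typical for all the columns, with $s_{\min}(M)\le t$. At this point $\|S\|,\|S'\|\ge1/2$.

Let $v$ be any column of $S$ that is appreciable at $U$. Discard the negligible singular values of $[v]$, and apply Lemmas 5.4 and 5.2(a). They show that all $k$ singular values of $[v]$ are appreciable. Hence $[v]r=I_k$ for some moderate matrix $r$.

Let $w^{\mathsf T}$ be an appreciable row of $S'$, and put $u=B^{\mathsf T}w$. By (4.2) applied to $\bar w$, the vector $u$ is appreciable. Multiplying (5.1) by $w^{\mathsf T}$ gives
$$\operatorname{Tr}\big(X[v]^{\mathsf T}[u]\big)=u^{\mathsf T}\hat Xv\approx0\qquad(X\in\mathfrak g_{\mathbb C},\ \|X\|\le1).\tag{5.3}$$

For $U(n)$, this says $[v]^{\mathsf T}[u]\approx0$. Multiplying by $r^{\mathsf T}$ gives $u\approx0$, a contradiction.

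### 5.4 The special orthogonal group

For $SO(n)$, relation (5.3) says only that $[v]^{\mathsf T}[u]\approx[u]^{\mathsf T}[v]$. Multiplying on the left by $r^{\mathsf T}$ gives $u\approx\beta v$, where $\beta=([u]r)^{\mathsf T}$ is moderate. Multiplying $[u]\approx\beta[v]$ by $r$ gives $\beta^{\mathsf T}\approx\beta$. We may therefore take $\beta$ symmetric.

**Step 1: $\beta$ intertwines $T$ with its dual.** Put $T^\vee=I-T^{\mathsf T}$. Since $U^{\mathsf T}=U^{-1}$, direct multiplication gives
$$M_{T^\vee}(U)\,B^{\mathsf T}=T^{\mathsf T}M_T(U)^{\mathsf T}.$$
So for every column of $S$ and every row of $S'$, the corresponding pair $(v,u)$ is a kernel field for $T\oplus T^\vee$. We choose $U$ in Section 5.3 to be typical for all these pairs as well.

Now $(v,u)\approx(v,\beta v)$. The matrix $\binom I\beta[v]$ has rank $k$, its nonzero singular values are appreciable, and its range is the graph of $\beta$. Apply Lemma 5.4 to $T\oplus T^\vee$. Multiply the conclusion by $(-\beta,\ I)$ on the left and by $\binom I\beta$ on the right. For every appreciable column $v$, we obtain a moderate symmetric $\beta$ with
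$$u\approx\beta v,\qquad \beta T\sim T^\vee\beta.\tag{5.4}$$

**Step 2: reduction to $T=T^\vee$.** Since $u$ is appreciable, $\beta$ is not negligible. By Lemma 5.2(b), $\beta^{-1}$ is moderate. The Takagi factorization [16, §4.4] gives $\beta=g^{\mathsf T}g$ with $g^{\pm1}$ moderate.

The matrix $T_1=gTg^{-1}$ is bad, and (5.4) gives $T_1\sim T_1^\vee$. Apply Lemma 5.1 to $\frac12(T_1+T_1^\vee)\sim T_1$. The compression is taken in a real basis, so it commutes with transposition. We may thus start again with a bad $T$, with the same $k$, such that $T=T^\vee$. That is, $T=\frac12(I+A)$ with $A^{\mathsf T}=-A$.

**Step 3: two small singular values.** Apart from the fixed eigenvalue $1$ in odd dimension, the eigenangles of a Haar element of $SO(n)$ have one-point intensity at most $Cn$ [19, §3.2]. Hence $\mathbb P\{s_{\min}(I+U)\le s\}\le Cns$. So there is an event of appreciable probability on which $s_{\min}(M)\le t$ and $(I+U)^{-1}$ is uniformly moderate.

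On this event, $\Omega=(\hat U-I)(\hat U+I)^{-1}$ is moderate and skew-symmetric, and $M=\frac12(I+A\Omega)(I+\hat U)$. Moreover,
$$\begin{pmatrix}A&-I\\ I&\Omega\end{pmatrix}=\begin{pmatrix}I&A\\0&I\end{pmatrix}\begin{pmatrix}0&-(I+A\Omega)\\ I&0\end{pmatrix}\begin{pmatrix}I&\Omega\\0&I\end{pmatrix}.$$
The left side is complex skew-symmetric of even size, so its singular values have even multiplicity [16, §4.4]. The two outer factors and their inverses are moderate. Consequently $M$ has two uniformly negligible singular values on this event. After enlarging the negligible number $t$, both are at most $t$.

**Step 4: contradiction.** Define $S,S'$ using the new $t$, and choose the typical point inside the event of Step 3. Then $S$ has two eigenvalues at least $1/2$. So it has two columns $v,v'$ with $v\wedge v'$ appreciable. Each has norm at most one, so each is appreciable.

Apply (5.4) to both columns, with the same $u$. We get $u\approx\beta v\approx\beta'v'$, where $\beta T\sim T\beta$ and $\beta'T\sim T\beta'$. Let $\lambda$ be an eigenvalue of $\beta$. Lemma 5.2(b), applied to the singular matrix $\beta-\lambda I$, gives $\beta\approx\lambda I$. Likewise $\beta'\approx\lambda'I$.

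Thus $\lambda v\approx u\approx\lambda'v'$, and $\lambda$ is appreciable. It follows that $v\wedge v'\approx0$, a contradiction. This proves Proposition 3.2 and completes the proof of Theorem 1.1. ∎

## 6. Determinants and Brown measures

We use asymptotic freeness [22, 7] in the following form. If $\mathbf A_n\to\mathbf a$ jointly in $*$-moments, then the expected $*$-moments of $(\mathbf A_n,\mathbf U)$ converge to those of $(\mathbf a,\mathbf u)$. This holds for $U(n)$ and $O(n)$. It holds for $SO(n)$ too, because polynomials of degree less than $n$ in the entries have the same integral over $SO(n)$ and $O(n)$. By Lemma 2.3, the convergence is almost sure.

Put
$$h_Y(z)=\operatorname{tr}\log|Y-z|,\qquad h^\delta_Y(z)=\operatorname{tr}\log\max(|Y-z|,\delta),\qquad \ell_Y(\delta)=\int_0^\delta\nu_Y(t)\frac{dt}t.$$
Then $h_Y^\delta(z)-h_Y(z)=\ell_{Y-z}(\delta)$. Define $h_y,h_y^\delta$ in the same way for operators. Integrating (1.1) gives
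$$\mathbb E\,\ell_{P(\mathbf U)}(\delta)\le c^{-1}\ell_{P(\mathbf V)}(\delta^c)+C\delta^c\qquad(0<\delta<1).\tag{6.1}$$

Let $Y_n=p(\mathbf A_n,\mathbf U)$ and $y=p(\mathbf a,\mathbf u)$. Multiply $p$ by a small constant. We may then assume that $\|Y_n\|\le1/2$, and that $Y_n-z$ has bounded complexity for $z$ in the unit disc $\mathbb D$. For fixed $\delta>0$, moment convergence gives $h^\delta_{Y_n}\to h^\delta_y$ pointwise and boundedly on $\mathbb D$, almost surely. Also $h_y^\delta\downarrow h_y$ pointwise and in $L^1(\mathbb D)$ as $\delta\downarrow0$.

For each $n$, the bound (2.1) applies to $Y_n-z$ for all but finitely many $z$. So $\sum_n\mathbb E\|h_{Y_n}-\mathbb Eh_{Y_n}\|^4_{L^4(\mathbb D)}<\infty$. Since $\mu_Y=\frac1{2\pi}\Delta h_Y$, we conclude:
$$\mathbb Eh_{Y_n}\to h_y\ \text{ in }L^1(\mathbb D)\quad\Longrightarrow\quad\mu_{Y_n}\to\mu_y\ \text{ almost surely.}\tag{6.2}$$
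The hypothesis of (6.2) is deterministic, so it can be checked along subsequences.

*Proof of Theorem 1.4.* To see that (1) implies (2), choose a sample of the Haar matrices for which both the moments and the eigenvalue measures converge.

For the other assertions, write $Y_n^0=p(\mathbf A_n,\mathbf V_n)$ and suppose that
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\int_{\mathbb D}\ell_{Y_n^0-z}(\delta)\,d^2z=0.\tag{6.3}$$
By (6.1), $\lim_{\delta\downarrow0}\limsup_n\mathbb E\|h^\delta_{Y_n}-h_{Y_n}\|_{L^1(\mathbb D)}=0$. Hence $\mathbb Eh_{Y_n}\to h_y$ in $L^1(\mathbb D)$, and (6.2) gives (1). It remains to verify (6.3) in two cases.

First assume (2). The function $\lambda\mapsto\int_{\mathbb D}\log|z-\lambda|\,d^2z$ is continuous, so $\int_{\mathbb D}h_{Y_n^0}\to\int_{\mathbb D}h_{y_0}$. (Compare the second-moment criterion of [6].) Moment convergence gives the same for $h^\delta$. So the integral in (6.3) converges to $\int_{\mathbb D}(h^\delta_{y_0}-h_{y_0})$, which tends to zero with $\delta$.

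Next assume $\mathbf A_n$ is block diagonal, and take $\mathbf V_n=(I,\dots,I)$. Then $Y^0_n$ is a direct sum of blocks $Y'$ of size at most some fixed $q$. For $z\in\mathbb D$, the inequality $s_{\min}(Y'-z)\le t<1$ implies $|\det(Y'-z)|\le2^qt$. This places $z$ within $Ct^{1/q}$ of an eigenvalue of $Y'$. Hence $\int_{\mathbb D}\nu_{Y_n^0-z}(t)\,d^2z\le Ct^{2/q}$, which gives (6.3). ∎

*Proof of Theorem 1.2.* In the unitary case we may take the $A_{n,j}$ diagonal. In the real case we may take them block diagonal along $\{1,2\},\{3,4\},\dots$, by the real normal form with the $2\times2$ blocks listed first.

A Haar element of $O(n)$ is a Haar element of $SO(n)$ times an independent matrix $\operatorname{diag}(\pm1,1,\dots,1)$. We absorb these signs into the $A_{n,j}$ and treat each of the $2^m$ sign choices separately.

Every subsequence has a further subsequence along which $\mathbf A_n$ converges jointly, say to $(a_j')$. The operators $u_ja_j'u_j^*$ are $*$-free and normal, with distributions $\mu_j$. The block diagonal case above gives $\mathbb Eh_{Y_n}\to h_{p(a_1,\dots,a_m)}$ in $L^1(\mathbb D)$ along this subsequence. The limit does not depend on the subsequence, so (6.2) applies. ∎

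We also need a statement for a single $z$.

**Lemma 6.1.** Fix $z\in\mathbb D$, and regard $Y_n-z$ as a polynomial in $\mathbf U$. If $\liminf_n\sigma(Y_n-z)>0$, then $h_y(z)$ is finite, and $h_{Y_n}(z)\to h_y(z)$ in expectation and almost surely.

*Proof.* Choose $\mathbf V$ attaining $\sigma(Y_n-z)$. By (6.1), $\mathbb E\ell_{Y_n-z}(\delta)\le C\delta^c$ for all small $\delta$ and all large $n$. So every limit point of $\mathbb Eh_{Y_n}(z)$ lies within $C\delta^c$ of $h_y^\delta(z)$. Let $\delta\downarrow0$, and then use (2.1). ∎

*Proof of Theorem 1.5.* Carry out the construction of (3.2) with several variables and scalar coefficients. It gives $p=D+\alpha X(I+\Gamma X)^{-1}\beta$, where $X$ is diagonal with entries of the form $u_j-1$. Thus $p$ is the Schur complement of the invertible corner $I+\Gamma X$ in
$$\mathcal L=\begin{pmatrix}D&\alpha X\\-\beta&I+\Gamma X\end{pmatrix}=L_0\otimes1+\sum_{j=1}^mL_j\otimes u_j.$$
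So $\mathcal L$ is injective. By von Neumann dimension, there are no subspaces $E,F$ with $\dim F<\dim E$ and $L_jE\subset F$ for all $0\le j\le m$.

For a tuple with no such subspaces, the polynomial $\det\sum_{j=0}^mL_j\otimes X_j$ is nonzero on $M_n(\mathbb C)^{m+1}$ for every sufficiently large $n$. This is a theorem of Derksen and Makam [9], combined with King's description of the null cone [17]. We can take $X_0$ invertible, and then $X_0=I$. Since $U(n)$ is Zariski dense in $M_n(\mathbb C)$, we can take the other $X_j$ unitary.

Hence $p$ has invertible unitary evaluations in two consecutive dimensions. Direct sums of these give evaluations in all large dimensions, with uniformly bounded inverses. Apply Lemma 6.1 with $z=0$. ∎

## 7. Sums and products of non-normal matrices

By Lemma 6.1, it is enough to find one good unitary for almost every $z$. We find it by maximizing the determinant.

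**Lemma 7.1.** Let $n\ge2$ and $0<\eta\le1$. Let $A_1,A_2,B_1,B_2\in M_n(\mathbb C)$ have norm at most $2$. Put
$$Q(V)=A_1VB_1+A_2VB_2,\qquad A(\xi)=\xi_1A_1+\xi_2A_2,\qquad B(\xi)=\xi_2B_1-\xi_1B_2.$$
Assume that

- (i) some $A_j$ and some $B_i$ have least singular value greater than $\eta$;
- (ii) $\nu_{A(\xi)}(\eta)+\nu_{B(\xi)}(\eta)<1$ for every unit vector $\xi\in\mathbb C^2$.

Then $\max_{V\in U(n)}s_{\min}(Q(V))\ge c\eta^4$, with $c>0$ absolute.

*Proof.* Conditions (i) and (ii) are open and the conclusion is closed. So we may assume $\det Q\not\equiv0$. Choose $V\in U(n)$ maximizing $|\det Q(V)|$. Absorbing $V$ into $A_1,A_2$, assume $V=I$. Put $R=Q(I)^{-1}$, and define the $2\times2$ matrices
$$\Theta(x,y)=\big(y^{\mathsf T}B_iRA_jx\big)_{i,j=1}^2,\qquad x,y\in\mathbb C^n.$$
Then $\det Q(I+xy^{\mathsf T})/\det Q(I)=\det(I_2+\Theta(x,y))$. Below, all vectors have norm at most one and all implied constants are absolute.

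Consider matrices $W\oplus I$, where $W$ acts on a two-dimensional space containing $x$ and $\bar y$. The ratio $\det Q(W\oplus I)/\det Q(I)$ is a polynomial of degree at most four in the entries of $W$. It is bounded by one on $U(2)$. Since $U(2)$ is Zariski dense in $M_2(\mathbb C)$, its coefficients are $O(1)$. Thus $\det(I_2\pm\Theta(x,y))=O(1)$, so the eigenvalues of $\Theta(x,y)$ are $O(1)$.

Let $\Theta^\circ$ be the traceless part of $\Theta$. Then $\operatorname{Tr}\Theta^\circ(x,y)^2=O(1)$. We claim that, more generally,
$$\operatorname{Tr}\big(\Theta^\circ(x_0,y_0)\,\Theta^\circ(x_1,y_1)\big)=O(1).\tag{7.1}$$
Write $\Theta_{ab}=\Theta^\circ(x_a,y_b)$ and $\kappa=\operatorname{Tr}(\Theta_{00}\Theta_{11})$. The polynomial $\operatorname{Tr}\Theta^\circ(x_0+sx_1,y_0+s'y_1)^2$ in $s,s'$ has bounded coefficients. Reading them off gives $\operatorname{Tr}(\Theta_{10}\Theta_{01})=-\kappa+O(1)$, and shows that every other pairing of the four matrices is $O(1)$.

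Their Gram matrix for the trace form is therefore $\kappa$ times a signed permutation matrix, plus $O(1)$. It is singular, because traceless $2\times2$ matrices form a three-dimensional space. Hence $\kappa=O(1)$, which proves (7.1).

Let $g=\max\|\Theta(x,y)\|$, attained at $(x_0,y_0)$. By (i), $\|R\|\le g/\eta^2$. So it suffices to prove $g=O(\eta^{-2})$, and we may assume $g$ is large. Choose a unit vector $\xi$ such that $\Theta(x_0,y_0)$ is upper triangular in the orthonormal basis $\xi,(\bar\xi_2,-\bar\xi_1)$. In this basis write
$$\Theta^\circ(x_0,y_0)=\begin{pmatrix}\alpha_0&\beta_0\\0&-\alpha_0\end{pmatrix},\qquad\Theta^\circ(x,y)=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}.$$
Here $\alpha_0=O(1)$, $|\beta_0|\ge g/2$ and $|\beta|\le g$. By (7.1),
$$2\alpha_0\alpha+\beta_0\gamma=O(1),\qquad\alpha^2+\beta\gamma=O(1).$$
The first relation gives $g|\gamma|\le C(1+|\alpha|)$. The second then gives $|\alpha|^2\le C(1+|\alpha|)$. So $\alpha=O(1)$ and $\gamma=O(1/g)$. But $\gamma=y^{\mathsf T}B(\xi)RA(\xi)x$, and $x,y$ are arbitrary. Therefore
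$$\|B(\xi)RA(\xi)\|\le C/g.$$

By (ii), there are subspaces $E,F$ with $\dim E+\dim F>n$ on which $A(\xi)$ and $B(\xi)$, respectively, are bounded below by $\eta$. Then $RA(\xi)E$ meets $F$ nontrivially. Since $s_{\min}(R)\ge1/8$, we get $\|B(\xi)RA(\xi)\|\ge\eta^2/8$. Thus $g=O(\eta^{-2})$. ∎

*Proof of Theorem 1.3.* After scaling, assume $\|A_n\|,\|B_n\|\le1/4$. By (6.2), we may pass to subsequences and assume that $(A_n,B_n)$ converges jointly.

The eigenspaces of $a$ for distinct eigenvalues are linearly independent, so the traces of their projections sum to at most one. Hence $a$ has countably many eigenvalues, and so does $b$. Fix $z\in\mathbb D\setminus\{0\}$ that is neither a sum nor a product of an eigenvalue of $a$ and an eigenvalue of $b$.

The matrices $A_n+VB_nV^*-z$ and $A_nVB_nV^*-z$ have the same singular values as $(A_n-z)V+VB_n$ and $A_nVB_n-zV$, respectively. These have the form in Lemma 7.1:

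| | $(A_1,B_1,A_2,B_2)$ | limit of $A(\xi)$ | limit of $B(\xi)$ |
|---|---|---|---|
| sum | $(A_n-z,\ I,\ I,\ B_n)$ | $\xi_1(a-z)+\xi_2$ | $\xi_2-\xi_1b$ |
| product | $(A_n,\ B_n,\ I,\ -zI)$ | $\xi_1a+\xi_2$ | $\xi_2b+z\xi_1$ |

Condition (i) holds for $\eta<|z|$. Suppose that no $\eta>0$ satisfies (ii) for all large $n$. By compactness of the unit sphere and weak convergence of the singular value distributions, there is then a unit vector $\xi$ for which the kernel projections of the two limit operators have total trace at least one.

Neither limit operator is zero, since $a$ and $b$ are not scalars. So each kernel projection has trace less than one, and both kernels must be nonzero. In the first row, this makes $z-\xi_2/\xi_1$ an eigenvalue of $a$ and $\xi_2/\xi_1$ an eigenvalue of $b$. In the second row, the corresponding eigenvalues are $-\xi_2/\xi_1$ and $-z\xi_1/\xi_2$. Either conclusion contradicts the choice of $z$.

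Lemmas 7.1 and 6.1 now give $\mathbb Eh_{Y_n}(z)\to h_y(z)$ for all but countably many $z\in\mathbb D$, for both the sum and the product. Logarithmic potentials of probability measures on $\mathbb D$ are uniformly bounded in $L^2(\mathbb D)$. So the convergence holds in $L^1(\mathbb D)$, and (6.2) completes the proof. ∎

Theorem 1.3 is related to Śniady's regularization theorem [21], in which the added matrix is Ginibre. It shows that a Haar conjugate of any bounded sequence with a non-scalar limit also forces convergence to the Brown measure of the free sum.

## References

1. M. Banna, T. Mai, *Hölder continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information*, J. Funct. Anal. 279 (2020).
2. A. Basak, A. Dembo, *Limiting spectral distribution of sums of unitary and orthogonal matrices*, Electron. Commun. Probab. 18 (2013).
3. C. Bordenave, D. Chafaï, *Around the circular law*, Probab. Surv. 9 (2012).
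4. L. G. Brown, *Lidskiĭ's theorem in the type II case*, in Geometric Methods in Operator Algebras (Kyoto, 1983), 1986.
5. I. Charlesworth, D. Shlyakhtenko, *Free entropy dimension and regularity of non-commutative polynomials*, J. Funct. Anal. 271 (2016).
6. B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, *Brown measures and spectral convergence for arbitrary GUE polynomials*, arXiv:2611.12785.
7. B. Collins, P. Śniady, *Integration with respect to the Haar measure on unitary, orthogonal and symplectic group*, Comm. Math. Phys. 264 (2006).
8. N. Cook, A. Guionnet, J. Husson, *Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices*, Ann. Inst. Henri Poincaré Probab. Stat. 58 (2022).
9. H. Derksen, V. Makam, *Polynomial degree bounds for matrix semi-invariants*, Adv. Math. 310 (2017).
10. B. Driver, B. Hall, C.-W. Ho, T. Kemp, Y. Nemish, E. Nikitopoulos, F. Parraud, *Matrix random walks and the lima bean law*, preprint.
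11. A. Guionnet, M. Krishnapur, O. Zeitouni, *The single ring theorem*, Ann. of Math. 174 (2011).
12. Y. Han, *Brown measure convergence for the spectrum of polynomials in Ginibre matrices*, arXiv:2606.01664.
13. Y. Han, *Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints*, arXiv:2611.20657.
14. J. W. Helton, T. Mai, R. Speicher, *Applications of realizations (aka linearizations) to free probability*, J. Funct. Anal. 274 (2018).
15. C.-W. Ho, P. Zhong, *Deformed single ring theorems*, arXiv:2210.11147.
16. R. Horn, C. Johnson, *Matrix Analysis*, 2nd ed., Cambridge University Press, 2013.
17. A. D. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).
18. P. Linnell, *Division rings and group von Neumann algebras*, Forum Math. 5 (1993).
19. E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*, Cambridge University Press, 2019.
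20. M. Rudelson, R. Vershynin, *Invertibility of random matrices: unitary and orthogonal perturbations*, J. Amer. Math. Soc. 27 (2014).
21. P. Śniady, *Random regularization of Brown spectral measure*, J. Funct. Anal. 193 (2002).
22. D. Voiculescu, *Limit laws for random matrices and free products*, Invent. Math. 104 (1991).
23. M. S. Zhou, *Convergence of the laws of non-Hermitian sums of projections*, arXiv:2411.17159.
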